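# Subcubic-Space Exact Distance Sensitivity Oracles for Polynomially Many Failures

Claude

*Autonomous unpublished manuscript*

**Abstract.** An $f$-failure Distance Sensitivity Oracle ($f$-DSO) for a graph $G$ receives two vertices $s,t$ and a set $F$ of at most $f$ failed edges or vertices, and returns the exact distance from $s$ to $t$ in $G-F$. For $f=\omega(\log n)$, the published oracles need superpolynomial space or at least linear query time.

We show that for every constant $\delta\in(0,1]$ there is a $\gamma>0$ such that every weighted directed graph has a deterministic $n^\gamma$-DSO with space $O(n^{3-\delta/7})$ and query time $O(n^\delta)$. A second oracle takes $O(n^{2+\delta})$ space, which is almost optimal, and answers any $q$ queries that share a failure set in total time $O((n+q)n^\delta)$. Both rest on a compression theorem: given one static table of almost quadratic size, all distances in $G-F$ are described by $n^\delta$ hubs per vertex. Our bounds concern space and query time; the preprocessing uses exhaustive search.

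## 1 Introduction

We study how to store a graph with $n$ vertices and $m$ edges so that exact distances remain quickly available when parts of the graph fail.

**One or two failures.** For a single failure, $\widetilde O(n^2)$ space and constant query time suffice, even in weighted directed graphs [DTCR08, BK09]. Duan and Pettie [DP09] handle two failures within polylogarithmic factors of these bounds. Bilò, Cohen, Friedrich, and Schirneck [BCFS21] treat the problem as one of compression. For undirected graphs with weights in $[1,M]$, they store all single-source, single-failure distances in $O(M^{1/2}n^{3/2})$ words with $\widetilde O(1)$ query time, and show that this space is optimal up to the word size. Their argument combines two crossing detours by walking one of them backwards, and they note that directed graphs require different ideas.

**Many failures.** For edge failures in undirected graphs, Duan and Ren [DR22] and Dey and Gupta [DG24] obtain polynomial space, but query time superexponential in $f$. The algebraic oracles for directed graphs [BS19, KS23] depend polynomially on $f$, but need small weights and $\Omega(n)$ time per query. Harada and Terao [HT26] compute all replacement distances of a weighted directed graph in $O(n^{f+2})$ time for constant $f\ge2$, which matches the size of the uncompressed table. As Haeupler, Long, Roeyskoe, and Saranurak [HLRS26] observe, the known exact oracles of polynomial size lose sublinear query time once $f=\omega(\log n)$. Their own oracle tolerates polynomially many edge failures, but gives a constant-factor approximation and requires an undirected graph.

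### 1.1 Our Contribution

We show that polynomially many failures can be handled without approximation. All results hold for directed and undirected graphs with non-negative edge weights. Both oracles support edge and vertex failures.

**Theorem 1.** *For every $\delta\in(0,1]$ there is a $\gamma>0$ such that, for all $f\le n^\gamma$, every graph has a deterministic $f$-DSO with space $O(n^{3-\delta/7})$ and query time $O(n^\delta)$. The oracle reports a shortest path in additional time linear in its number of edges.*

Letting $\delta$ tend to zero slowly gives $O(n^3)$ space and $n^{o(1)}$ query time for every $f=n^{o(1)}$. When many queries concern the same failures, almost quadratic space is enough.

**Theorem 2.** *For every $\delta>0$ there is a $\gamma>0$ such that, for all $f\le n^\gamma$, every graph has a deterministic $f$-DSO with space $O(n^{2+\delta})$ that answers any online sequence of $q$ queries with a common failure set in total time $O((n+q)n^\delta)$.*

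The queries in Theorem 2 may all have different sources and targets. The space is optimal up to the factor $n^\delta$ and the word size, since $\Omega(n^2)$ bits are needed already for one source and one failure [BCFS21, Theorem 4].

Both oracles are based on the following structural result.

**Theorem 3.** *For every $\varepsilon>0$ there is a $\gamma>0$ such that the following holds for $f\le n^\gamma$ and large $n$. There are sets $H(a,b)$, $H^+(a,F)$, and $H^-(b,F)$ of at most $n^\varepsilon$ edges, each depending only on the indicated arguments, such that for all vertices $a,b$ and all sets $F$ of at most $f$ edges, deleting*
$$H(a,b)\cap H^+(a,F)\cap H^-(b,F)$$
*increases the distance from $a$ to $b$ at least as much as deleting $F$.*

### 1.2 Comparison with Previous Work

The table lists exact oracles. Here $M$ is the largest weight, $\mu\in[0,1]$ is a parameter, and $\omega$ is the matrix multiplication exponent.

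| Failures | Space | Query time | Setting | Reference |
|---|---|---|---|---|
| $1$ | $O(M^{1/2}n^{3/2})$ | $\widetilde O(1)$ | undirected, one source | [BCFS21] |
| $2$ | $\widetilde O(n^2)$ | $\widetilde O(1)$ | directed | [DP09] |
| $f$ | $O(fn^4)$ | $f^{O(f)}$ | undirected, edge failures | [DR22] |
| $f$ | $O(f^4n^2\log^2(nM))$ | $(f\log(nM))^{O(f^2)}$ | undirected, edge failures | [DG24] |
| $f$ | $\widetilde O(Mn^{2+\mu})$ | $\widetilde O(Mn^{2-\mu}f^2+Mnf^\omega)$ | directed, randomized | [BS19] |
| $n^\gamma$ | $O(n^{3-\delta/7})$ | $O(n^\delta)$ | directed | Theorem 1 |
| $n^\gamma$ | $O(n^{2+\delta})$ | $O((n+q)n^\delta)$ for $q$ queries | directed, common $F$ | Theorem 2 |

Like the oracle of Duan and Ren, and unlike the algebraic ones, ours are built by a search over all failure sets. We do not obtain polynomial preprocessing time. The constant $\gamma$ is also very small compared to $\delta$.

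### 1.3 Techniques

**Substitutes for the failure set.** Suppose deleting an edge set $R$ increases the distance from $a$ to $b$ at least as much as deleting $F$. Then the shortest path avoiding $F$ either uses an edge of $R$ or equals the shortest path avoiding $R$. This observation underlies the maximizers of Duan and Ren [DR22]. We construct sets $R$ that serve most pairs of a given group at once, and recurse on the remaining pairs. The construction uses sampling and reweighting in the style of Clarkson [Cla95]. Limiting the number of stored paths through any one edge is inspired by the congestion technique for dynamic shortest paths [PW20].

**Crossing paths.** The resulting hierarchy is too large to store. However, if many stored paths are too short to be correct, then many of them cross at the same failure. Switching from one to another at the crossing gives a further walk that is too short, and no edge has to be reversed. Theorem 3 then lets us locate the crossing approximately from the two endpoints of this walk. As a result, the part of the hierarchy that queries need can be indexed by triples of vertices.

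**Lazy queries.** The query algorithm computes shortest paths in a small graph whose edges may underestimate distances. Whenever it finds a wrong edge, it remembers the endpoints and consults the tables for the triples of remembered vertices. A Ramsey-type argument bounds the number of iterations.

**Open problems.** Can the query time of Theorem 1 be achieved in the space of Theorem 2? Our proof needs triples rather than pairs only because paths may arrive at different failures in opposite orders. It is also open whether these bounds can be obtained with polynomial preprocessing time, and whether query time $\mathrm{poly}(f,\log n)$ is possible in polynomial space.

## 2 Preliminaries

Let $G=(V,E,w)$ be a simple directed graph whose weights are non-negative integers that fit into a machine word. Space is measured in words. It suffices to treat edge failures in directed graphs: an undirected edge becomes two arcs, and a vertex that may fail is split into two vertices joined by an edge of weight zero.

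For $X\subseteq E$, let $d_X(a,b)$ be the distance in $G-X$, possibly $\infty$. The letter $F$ always denotes a set of at most $f$ edges, and $f$ is called the *sensitivity*.

We write $\gamma\ll\varepsilon$ if $\gamma$ is a positive constant that is sufficiently small in terms of $\varepsilon$. In Sections 3 to 5, the *parameter* $\varepsilon\in(0,1)$ is an arbitrary constant, $f\le n^\gamma$ with $\gamma\ll\varepsilon$, and $n$ is sufficiently large. In particular, if $\varepsilon_1\ll\varepsilon_2$, those results can be applied with parameter $\varepsilon_2$ and sensitivity $n^{\varepsilon_1}$. The $O$-notation may hide dependence on such constants, except in exponents of $n$, where the hidden constant is absolute.

The next lemma is a variant of the isolation lemma [MVV87]. It is proved in Appendix A.

**Lemma 4.** *For every integer $h\ge1$, the weights can be replaced by positive integers with $O(h\log n)$ additional bits, so that original distances are recovered by integer division and the following holds for all vertices $s,a,b$ and sets $X,Y$ of at most $h$ edges. If $d_X(s,a)<\infty$ and a shortest $a$-$b$-path in $G-Y$ meets $X$, then $d_X(s,a)+d_Y(a,b)\ne d_X(s,b)$.*

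In the preprocessing and its analysis, we break all remaining ties by adding $2^i$ times an infinitesimal to the weight of the $i$-th edge. The shortest path $P_X(a,b)$ in $G-X$ is then unique for every $X$. Equalities and weak inequalities between lengths remain true when the infinitesimals are dropped, so the query algorithms ignore them.

An *$f$-path* is a path $P_F(a,b)$ with $|F|\le f$. Subpaths of $f$-paths are $f$-paths. The shortest paths leaving a vertex form its *out-tree*, and those entering it form its *in-tree*.

## 3 Compressing Replacement Distances

In this section, we prove Theorem 3. We begin with a single edge set that is at least as harmful as any failure set, for most pairs of vertices.

**Lemma 5.** *Let $(u,v)$ be a random pair of vertices with an arbitrary distribution, and let $0<\eta<1$. There is a set $R$ of $O(f^2\eta^{-1}\log n)$ edges such that every $F$ satisfies $\Pr[d_F(u,v)>d_R(u,v)]\le\eta$.*

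*Proof.* Start with $R=\emptyset$, and let $\mathcal F$ be the family of sets $F$ that violate the claim. Draw $F_0,\dots,F_r$ independently and uniformly from $\mathcal F$, where $r=\lceil2/\eta\rceil$. For a fixed pair, $d_{F_0}(u,v)$ is strictly larger than all other $d_{F_i}(u,v)$ with probability at most $1/(r+1)\le\eta/2$, by symmetry. Deleting $X=F_1\cup\dots\cup F_r$ is at least as harmful as deleting any one of these sets.

We can therefore fix $X$ so that the average of $\Pr[d_{F_0}(u,v)>d_X(u,v)]$ over $F_0\in\mathcal F$ is at most $\eta/2$. By Markov's inequality, adding $X$ to $R$ removes at least half of $\mathcal F$. After $O(f\log n)$ repetitions, $\mathcal F$ is empty. ∎

Set $K=n^{\varepsilon/4}$, $J=f\lceil\log_2(3m)\rceil+1$, and $\theta=1/(4KJ)$. Given a probability distribution $y$ on $E$, the *front* of a path is its shortest prefix of mass at least $\theta$, and its *back* is its shortest suffix of mass at least $\theta$. If the path has mass less than $\theta$, both are the whole path. The front and the back are the two *ends* of the path.

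**Lemma 6.** *For every non-empty $S\subseteq V\times V$, there are distributions $y_j$ and edge sets $R_j,Y_j$, for $1\le j\le J$, with $|R_j|\le K^2(f\log n)^{O(1)}$ and the following properties. Ends are taken with respect to $y_j$.*

1. *If $d_{R_j}(a,b)<d_F(a,b)$, then $F$ meets an end of $P_{R_j}(a,b)$.*
2. *Each edge outside $Y_j$ lies in an end of $P_{R_j}(a,b)$ for at most $|S|/K$ pairs $(a,b)\in S$.*
3. *Every $F$ is disjoint from some $Y_j$.*

*Proof.* Give each edge a counter, initially $1$. In round $j$, let $y_j$ be proportional to the counters. Draw two edges independently from $y_j$, and let $u$ be the head of the first and $v$ the tail of the second. Let $R_j$ consist of the set from Lemma 5 for this pair and $\eta=\theta^2/2$, together with the at most $1/\theta$ edges of mass at least $\theta$. Let $Y_j$ contain the edges that lie in an end for more than $|S|/K$ pairs of $S$, and double their counters. Property 2 and the size bound are immediate.

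For Property 1, suppose $F$ misses both ends. The path is shorter than $d_F(a,b)$, so it contains an edge of $F$, which lies between the ends. Both ends thus have mass at least $\theta$. With probability at least $\theta^2>\eta$, the first random edge is in the front and the second is in the back. Hence there are $u$ on the front and $v$ on the back with $d_F(u,v)\le d_{R_j}(u,v)$. Replacing the subpath between them shows $d_F(a,b)\le d_{R_j}(a,b)$, a contradiction.

For Property 3, every end has mass less than $2\theta$, because the path avoids $R_j$. Summing over $S$ gives $y_j(Y_j)\le4\theta K=1/J$. The sum of all counters therefore stays at most $m(1+1/J)^J<3m$. So each edge belongs to at most $\log_2(3m)$ of the sets $Y_j$, and $F$ meets fewer than $J$ of them. ∎

**The hierarchy.** A *node* $\nu$ consists of a set $S_\nu$ of pairs and one of the $J$ triples $(y_\nu,R_\nu,Y_\nu)$ that Lemma 6 provides for it. We write $P_\nu$ for $P_{R_\nu}$ and take the ends of these paths with respect to $y_\nu$.

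The *roots* are the $J$ nodes for $V\times V$. For an edge $e\notin Y_\nu$, let $S_{\nu,e}$ contain the pairs $(a,b)\in S_\nu$ for which $e$ lies in an end of $P_\nu(a,b)$. If this set is non-empty, its $J$ nodes are the *$e$-children* of $\nu$. Since $|S_{\nu,e}|\le|S_\nu|/K$, the hierarchy has at most $c=\lfloor8/\varepsilon\rfloor+1$ levels and $n^{O(c)}$ nodes.

**Leaders and records.** We use a random order of the edges, as in least-element lists [Coh97]. At a node $\nu$, the *leader* of a path is its least edge outside $Y_\nu$, if there is one. The *records* of a path are the leaders of its prefixes and suffixes.

In a random order, the number of prefix minima of a sequence of at most $n$ edges is a sum of independent indicator variables with mean at most $1+\ln n$. By a Chernoff bound and a union bound, we can fix an order in which $P_\nu(a,b)$ has $O(\log n)$ records, for all nodes $\nu$ and all $a,b\in V$.

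**Segments.** In each graph $G-R_\nu$, use heavy paths [ST83] to partition the edges of every out-tree and in-tree into directed *chains*, so that any path from or to the root meets $O(\log n)$ chains. Cut both ends of $P_\nu(a,b)$ wherever they change chains in the out-tree of $a$ or in the in-tree of $b$. This gives $O(\log n)$ *segments*.

Let $\mathcal W(a,b,F)$ be the smallest set of nodes that contains the roots and is closed under the following rule: if it contains $\nu$, and $e$ is the leader of a segment of $P_\nu(a,b)$ that meets $F$, then it contains the $e$-children of $\nu$. Define its superset $\mathcal W(a,b)$ by dropping the condition that the segment meets $F$. Every $\nu\in\mathcal W(a,b)$ has $(a,b)\in S_\nu$.

**Lemma 7.** *Each of the sets $\mathcal W(a,b)$, $\bigcup_b\mathcal W(a,b,F)$, and $\bigcup_a\mathcal W(a,b,F)$ has $(f\log n)^{O(c)}$ nodes. Moreover, for all $a,b,F$, some $\nu\in\mathcal W(a,b,F)$ satisfies $d_{R_\nu}(a,b)\ge d_F(a,b)$.*

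*Proof.* A node has $O(J\log n)$ children in $\mathcal W(a,b)$, which gives the first bound.

For the second, fix $a$, $\nu$, and $x\in F$. Whatever $b$ is, a segment containing $x$ is a subpath of the chain containing $x$ in the out-tree of $a$. Its leader is a record of the part of this chain that ends with $x$, or of the part that starts with $x$. This leaves $O(\log n)$ possible leaders, so $\nu$ has $O(fJ\log n)$ children in the union. The third bound follows in the same way from the in-tree of $b$.

For the last claim, start at a root $\nu$ with $F\cap Y_\nu=\emptyset$. If $d_{R_\nu}(a,b)<d_F(a,b)$, some segment meets $F$. It has a leader $e$, since $F$ misses $Y_\nu$. Move to an $e$-child whose set $Y$ misses $F$, and repeat. The process stops because the hierarchy is finite. ∎

*Proof of Theorem 3.* Let $H(a,b)$, $H^+(a,F)$, and $H^-(b,F)$ be the unions of $R_\nu$ over the three sets of nodes in Lemma 7, in that order. They have at most $n^{\varepsilon/2}(f\log n)^{O(c)}\le n^\varepsilon$ edges. Their intersection contains the set $R_\nu$ from the last claim of the lemma. ∎

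Call the paths $P_\nu(a,b)$ with $\nu\in\mathcal W(a,b)$ *static*. There are at most $n^\varepsilon$ per pair. The *label* $L(v,F)$ contains the shortest paths in $G-F$ from $v$ to the tails of the edges in $H^+(v,F)$, and from the heads of the edges in $H^-(v,F)$ to $v$. Static paths and label paths are $n^\varepsilon$-paths. Lemma 7 and uniqueness give a hub labeling [CHKZ03] of $G-F$ relative to the static paths.

**Corollary 8.** *If $P_F(a,b)$ exists, there is a node $\nu\in\mathcal W(a,b,F)$ such that either $P_F(a,b)=P_\nu(a,b)$, or $P_F(a,b)$ uses an edge $(u,v)\in R_\nu\subseteq H^+(a,F)\cap H^-(b,F)$. In the second case, it consists of a path in $L(a,F)$, this edge, and a path in $L(b,F)$.*

## 4 Certifying Many Pairs with One Edge Set

For a source $s$ and a failure set $F$, write $\alpha(v)=d_F(s,v)$. We say that an edge set $R$ *certifies* the pair $(a,b)$ if
$$\alpha(a)+d_R(a,b)\ge\alpha(b).$$
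That is, a shortcut of length $d_R(a,b)$ from $a$ to $b$ would not reduce any distance from $s$ in $G-F$. The next lemma shows that in any long sequence of pairs, some pairs have a common certificate that can be looked up from their endpoints.

**Lemma 9.** *For every set $T$ of at most three vertices, there is a family $\mathcal N(T)$ of at most $n^\varepsilon$ edge sets, each of size at most $n^\varepsilon$, such that the following holds for all $s$ and $F$. Every sequence of at least $n^\varepsilon$ pairs $(a,b)$ with $\alpha(a)<\infty$ has a subsequence $(a_1,b_1),\dots,(a_5,b_5)$ that is certified by one set $R$ with*
$$R\in\mathcal N(\{a_k,b_{k-1},b_{k+1}\})\cap\mathcal N(\{b_k,a_{k-1},a_{k+1}\})\qquad\text{for }k=2,3,4.$$
*If in addition $\alpha(b_k)\le\alpha(a_l)$ for all $k<l$, then $R\in\mathcal N(\{a_k,b_l\})$ for all $k<l$.*

We need a standard recursive tree decomposition, proved in Appendix A.

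**Lemma 10.** *Let $B\ge2$, and let $D$ be an integer with $B^D>n$. In an out-tree with at most $n$ vertices, each edge can be assigned at most $DB$ vertices, its* marks, *with the following property. Every path from the root splits into $D$ consecutive, possibly empty* blocks, *and the last vertex of a block is a mark of every edge in that block. The same holds for in-trees, with the first vertex of each block.*

The rest of this section proves Lemma 9. Take the hierarchy with parameter $\varepsilon$, which has at most $c$ levels. Put $\beta=\varepsilon/(4c)$, $B=n^\beta$, and $D=\lfloor1/\beta\rfloor+1$. Apply Lemma 10 to all out-trees and in-trees in all graphs $G-R_\nu$. Choose $\gamma\ll\zeta\ll\beta$. The sets $H,H^+,H^-$ below come from a separate application of Theorem 3 with parameter $\zeta$.

**The families.** A pair $(a,b)\in V\times V$ *reveals* an edge $e$ at a node $\nu$ if there are an edge $z\in H(a,b)$ and a vertex $u$ such that, in $G-R_\nu$,

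- $u$ is a mark of $z$ in the out-tree of $a$ or in the in-tree of $b$, and
- $e$ is a record of $P_\nu(a,u)$ or of its front, or a record of $P_\nu(u,b)$ or of its back.

A pair reveals $O(n^{\zeta+\beta}\log n)$ edges at each node.

All roots are *reachable* from $T$. If $\nu$ is reachable and a pair in $T\times T$ reveals $e$ at $\nu$, then the $e$-children of $\nu$ are reachable. Let $\mathcal N(T)$ consist of the sets $R_\nu$ of the reachable nodes. Each node has at most $n^{3\beta}$ reachable children, so $|\mathcal N(T)|\le cn^{3\beta c}\le n^\varepsilon$.

**The descent.** Fix $s$, $F$, and the sequence. We maintain a node $\nu$ with $F\cap Y_\nu=\emptyset$ and a subsequence of pairs $(a_k,b_k)\in S_\nu$. We start with a suitable root and the whole sequence. If $R_\nu$ certifies at least half of the current pairs, we keep those and stop.

Otherwise, we keep the uncertified pairs. Their paths $Q_k=P_\nu(a_k,b_k)$ satisfy
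$$\alpha(a_k)+w(Q_k)<\alpha(b_k)\le\alpha(a_k)+d_F(a_k,b_k).\tag{1}$$
By Lemma 6, $F$ meets an end of each $Q_k$. One *round* thins out the sequence in four steps.

1. *A common failure.* At the cost of a factor $2f$, some $x\in F$ lies in all fronts or in all backs. Split each $Q_k$ at the head $v$ of $x$ into a prefix and a suffix. Divide the prefix into $D$ blocks using the out-tree of $a_k$, and the suffix into $D$ blocks using the in-tree of $b_k$.

2. *Private and shared blocks.* Consider the $2D$ block positions in turn. The blocks at one position are directed subpaths of a single tree, namely the in-tree or the out-tree of $v$. Among $r$ such subpaths, either $\sqrt r$ have a common edge or $\sqrt r$ are pairwise edge-disjoint. To see this, take all empty subpaths, and then repeatedly pick a subpath whose topmost edge is deepest and discard those that meet it. All discarded subpaths contain that topmost edge. We keep such a subfamily, and call the blocks at this position *shared* or *private*, respectively.

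   After all positions are treated, let $C$ be the maximal subpath containing $x$ that is common to all remaining $Q_k$. By uniqueness, $C$ extends to the common edge of every shared position. Hence the last vertex of every shared prefix block and the first vertex of every shared suffix block lie on $C$.

3. *A common leader.* Let $I_k$ be the intersection of $C$ with the end of $Q_k$ chosen in Step 1. It is a prefix or a suffix of $C$ and contains $x\notin Y_\nu$. Its leader is thus a record of $C$. At the cost of a factor $O(\log n)$, all $I_k$ have the same leader $e$.

4. *Monotone arrival times.* Let $\tau_k=\alpha(a_k)+d_{R_\nu}(a_k,v)$. By the Erdős–Szekeres theorem [ES35], among $r$ pairs there are at least $\sqrt r$ on which $\tau_k$ is non-decreasing or non-increasing. We keep those.

All remaining pairs belong to $S_{\nu,e}$. We continue at an $e$-child whose set $Y$ misses $F$. The properties established in a round are preserved by later thinning.

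There are fewer than $c$ rounds, and each takes $2D+1$ square roots. When the descent stops, the number of remaining pairs is therefore at least
$$n^{\varepsilon\,2^{-(2D+1)c}}\big/(f\log n)^{O(c)}\ \ge\ n^{2\zeta},$$
by the choice of $\zeta$ and $\gamma$. They are all certified by the set $R$ of the final node.

**Choosing five pairs.** Two distinct indices $k,l$ *conflict* if, in some round, a private block of $Q_k$ meets $H^+(a_l,F)\cup H^-(b_l,F)$, or the same holds with $k$ and $l$ exchanged. An edge lies in at most one private block per position and round. So each $l$ accounts for at most $4cDn^\zeta$ conflicts, and the conflict graph has average degree $O(n^\zeta)$. By Turán's theorem, there are five indices without conflicts. Renumber them $1,\dots,5$ in order.

**Claim.** *Consider any round, with node $\nu$ and leader $e$. If $k\ne l$ are among the five indices and $\tau_k\le\tau_l$, then $(a_k,b_l)$ reveals $e$ at $\nu$.*

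*Proof.* Let $W$ be the prefix of $Q_k$ followed by the suffix of $Q_l$. From $\tau_k\le\tau_l$ and (1),
$$\alpha(a_k)+w(W)\le\alpha(a_l)+w(Q_l)<\alpha(b_l)\le\alpha(a_k)+d_F(a_k,b_l).$$
So $W$ is shorter than $d_F(a_k,b_l)$. By Theorem 3, it contains an edge
$$z\in H(a_k,b_l)\cap H^+(a_k,F)\cap H^-(b_l,F).$$
As $k$ and $l$ do not conflict, $z$ lies in a shared prefix block of $Q_k$ or a shared suffix block of $Q_l$. By Step 2, $z$ has a mark $u$ on $C$, in the out-tree of $a_k$ or the in-tree of $b_l$. Since $u$ lies on both paths, $P_\nu(a_k,u)$ is an initial part of $Q_k$ and $P_\nu(u,b_l)$ is a final part of $Q_l$.

Suppose Step 1 chose the fronts, so that $I_k$ is a prefix of $C$. If $u$ lies on $I_k$, then $I_k$ is a suffix of $P_\nu(a_k,u)$ followed by a prefix of $P_\nu(u,b_l)$. Its leader $e$ is then a record of one of these two paths. Otherwise, the front of $Q_k$ ends before $u$. It is then also the front of $P_\nu(a_k,u)$ and has $I_k$ as a suffix, so $e$ is one of its records. If Step 1 chose the backs, the symmetric argument applies to $I_l$. ∎

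Let $k\in\{2,3,4\}$. By monotonicity, in each round one of $l=k\pm1$ has $\tau_l\ge\tau_k$. The claim shows that every node of the descent is reachable from $\{a_k,b_{k-1},b_{k+1}\}$. Likewise, one of $l=k\pm1$ has $\tau_l\le\tau_k$, so every node is reachable from $\{b_k,a_{k-1},a_{k+1}\}$.

Under the additional assumption, $k<l$ implies $\tau_k<\alpha(b_k)\le\alpha(a_l)\le\tau_l$ in every round. Then $\{a_k,b_l\}$ suffices. This proves Lemma 9. ∎

## 5 A Dictionary for Replacement Paths

The oracles must test whether a stored path contains a failure, but cannot afford to list the edges of every stored path. For edge failures in undirected graphs, one can use the restoration lemma [ABKCM02]. The following substitute works in directed graphs.

**Lemma 11.** *There is a set $\mathcal D$ of paths with at most $n^{2+\varepsilon}$ edges in total such that every $f$-path is a concatenation of at most $n^\varepsilon$ paths in $\mathcal D$.*

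*Proof.* Let $\gamma\ll\varepsilon_1\ll\varepsilon_2\ll\varepsilon$. Take the families $\mathcal N$ with parameter $\varepsilon_1$. Take static paths and labels with parameter $\varepsilon_2$ and sensitivity $n^{\varepsilon_1}$.

A vertex $v$ *knows* $R$ if $R\in\mathcal N(\{v,v'\})$ for some $v'$. It *owns* the static paths starting at $v$ and the paths in $L(v,R)$ for all $R$ that it knows. These are $O(n^{1+2\varepsilon_2})$ paths. An $a$-$b$-path is *cheap* if it is a concatenation of at most three paths, each of which is a single edge or is owned by $a$ or $b$.

Fix $P=P_F(s,t)$. We first show that among any edge-disjoint subpaths of $P$, at most $5n^{4\varepsilon_1}$ are not cheap. Say that $R$ *covers* a subpath from $a$ to $b$ if it certifies $(a,b)$ and both endpoints know it. Scan the subpaths in order along $P$. Select a subpath unless it is covered by a set in some $\mathcal N(\{u,v\})$, where $u,v$ are endpoints of previously selected subpaths.

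If at least $n^{\varepsilon_1}$ subpaths were selected, Lemma 9 would apply to them with its additional assumption. It would give five of them and a set $R\in\mathcal N(\{a_1,b_2\})$ that covers the third, contradicting the selection rule. So fewer than $n^{\varepsilon_1}$ are selected, and all others are covered by sets with at most $4n^{4\varepsilon_1}$ edges in total. A subpath that is covered by $R$ and avoids $R$ has length $\alpha(b)-\alpha(a)\le d_R(a,b)$. It thus equals $P_R(a,b)$ and is cheap by Corollary 8. This proves the bound.

There are $n^{O(f)}$ different $f$-paths. By the standard hitting set bound, there are nested sets $V_1\supseteq V_2\supseteq\dots\supseteq V_{\lceil\log_2n\rceil}$ with $|V_i|=O(2^{-i}nf\log n)$ such that every $f$-path with $2^i$ edges has an inner vertex in $V_i$. Let $\mathcal D$ contain all single edges and, for each $i$ and $v\in V_i$, the paths owned by $v$ that have at most $2^{i+1}$ edges. Its total size is $O(n^{2+2\varepsilon_2}f\log^2n)\le n^{2+\varepsilon}$.

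To decompose $P$, begin with $P$ as the only *open* piece and process $i=\lceil\log_2n\rceil,\dots,1$. Before step $i$, each open piece has at most $2^{i+2}$ edges and its endpoints lie in $V_i\cup\{s,t\}$. Divide it into at most four runs of $2^i$ edges and a shorter remainder, and cut it at one vertex of $V_i$ inside each run. This gives at most five pieces of at most $2^{i+1}$ edges. Close every cheap piece with both endpoints in $V_i$; its parts belong to $\mathcal D$.

After each step, at most $5n^{4\varepsilon_1}+2$ pieces remain open. At the end they have at most four edges, and we split them into single edges. In total, we use $O(n^{4\varepsilon_1}\log n)\le n^\varepsilon$ paths. ∎

We store the edges of each path in $\mathcal D$ both in path order and in a sorted array. The *handle* of an $f$-path consists of its length and pointers to its at most $n^\varepsilon$ parts. Given a handle, we can test whether the path meets a set $X$ in $O(|X|n^\varepsilon\log n)$ time, and list the path in linear time.

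## 6 Using Certificates to Build DSOs

We now prove Theorem 1. Choose $\gamma\ll\varepsilon_1\ll\varepsilon_2\ll\varepsilon_3\ll\delta$ and apply Lemma 4 with $h=\lceil n^{\varepsilon_1}\rceil$. The longer numbers cost a factor $n^{O(\varepsilon_1)}$ in space and time. We use

- the families $\mathcal N$ with parameter $\varepsilon_1$ and sensitivity $f$,
- static paths and labels with parameter $\varepsilon_2$ and sensitivity $n^{\varepsilon_1}$, and
- the dictionary with parameter $\varepsilon_3$ and sensitivity $n^{\varepsilon_2}$.

**The data structure.** Partition $V$ into $p=\lceil n^{2\delta/13}\rceil$ classes of size $O(n/p)$. A set $\{u,v,v'\}$ of not necessarily distinct vertices is *admissible* if $v$ and $v'$ are in the same class. There are $O(n^3/p)$ admissible sets. An edge set $R$ is *attached* to a vertex if $R=\emptyset$, or if $R\in\mathcal N(T)$ for an admissible $T$ containing that vertex.

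We store the dictionary, all static paths, and $\mathcal N(T)$ for each admissible $T$. For every $R$ attached to $v$, we store $H^+(v,R)$, $H^-(v,R)$, and $L(v,R)$ in a search tree with key $(v,R)$. Static and label paths are stored as handles, and edges are stored with their weights. The space is $n^{3+O(\varepsilon_3)}/p=O(n^{3-\delta/7})$.

If $R$ is attached to both $a$ and $b$, we can find a shortest $a$-$b$-path in $G-R$ in time $n^{O(\varepsilon_3)}$. By Corollary 8, it suffices to compare the static $a$-$b$-paths that avoid $R$ with the concatenations through the edges of $(H^+(a,R)\cap H^-(b,R))\setminus R$.

**The query algorithm.** The *type* of a pair $(a,b)$ is the ordered pair of its classes. On a query $(s,t,F)$, we keep an initially empty list of *selected* pairs. The *open sets* of a type are $\emptyset$ and the members of $\mathcal N(T)$, for all admissible $T$ formed from endpoints of selected pairs of that type. We repeat the following steps.

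1. Let $Z$ be the union of all open sets. Let $U$ consist of $s$, $t$, and the endpoints of the edges in $Z$.
2. Build a graph $A$ on $U$. It contains the edges of $Z\setminus F$. For distinct $a,b\in U$, it also contains a *shortcut* of length $\ell(a,b)=\max_R d_R(a,b)$, unless this is infinite. The maximum ranges over the open sets of the type of $(a,b)$ that are attached to both $a$ and $b$. The shortcut represents the path found for a maximizing $R$, and is *broken* if that path meets $F$.
3. Compute a shortest $s$-$t$-path in $A$. If none exists, return $\infty$. If it has no broken shortcut, return it. Otherwise, select the endpoints $(a,b)$ of its first broken shortcut.

**Correctness.** For every $v\in U$, the distance from $s$ to $v$ in $A$ is at most $\alpha(v)$. Indeed, remove the edges of $Z$ from $P_F(s,v)$; these edges are present in $A$. Each remaining subpath joins two vertices of $U$ and avoids all open sets, so it is at least as long as the corresponding shortcut.

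Conversely, a path in $A$ without broken shortcuts represents a walk in $G-F$ of the same length. So every returned answer is correct, and the path can be listed from its handles.

**Query time.** Consider the moment when $(a,b)$ is selected. The part of the path before this shortcut represents a walk in $G-F$ of length at most $\alpha(a)$. Its length is therefore exactly $\alpha(a)$, which is finite. It follows that $\alpha(a)+\ell(a,b)\le\alpha(b)$. As the shortcut is broken, Lemma 4 makes this inequality strict. Hence no open set of its type that is attached to both $a$ and $b$ certifies $(a,b)$.

Suppose at least $n^{\varepsilon_1}$ pairs of one type are selected. Apply Lemma 9 to them in the order of selection, obtaining five pairs and a set $R$. All triples in the lemma are admissible, because the pairs have the same type. Since $R\in\mathcal N(\{a_2,b_1,b_3\})$, the set $R$ was open when $(a_4,b_4)$ was selected. By the case $k=4$, it is attached to both $a_4$ and $b_4$. It also certifies this pair, a contradiction.

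There are thus at most $p^2n^{\varepsilon_1}+1$ iterations. Each type has $n^{O(\varepsilon_1)}$ open sets, so $|U|\le p^2n^{O(\varepsilon_1)}$. Building $A$ and running Dijkstra's algorithm takes $p^4n^{O(\varepsilon_3)}$ time. The total is $p^6n^{O(\varepsilon_3)}=O(n^\delta)$, which proves Theorem 1. ∎

### 6.1 Almost Quadratic Space

To prove Theorem 2, make the weights positive using Lemma 4 with $h=1$, and let $\gamma\ll\varepsilon_1\ll\varepsilon_2\ll\delta$. Use the hierarchy with parameter $\varepsilon_1$, and the dictionary with parameter $\varepsilon_2$ and sensitivity $n^{\varepsilon_1}$. For every pair $(a,b)$, store the forest $\mathcal W(a,b)$. Each of its nodes holds $R_\nu$, handles for $P_\nu(a,b)$ and its segments, and pointers from the segments to the corresponding children. This takes $n^{2+O(\varepsilon_2)}$ space.

Given $F$, we find $\mathcal W(a,b,F)$ in time $n^{O(\varepsilon_2)}$ by testing which segments meet $F$. By Corollary 8, $d_F(a,b)$ is the minimum, over $\nu\in\mathcal W(a,b,F)$, of the following terms:

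- $w(P_\nu(a,b))$, if this path exists and avoids $F$;
- $d_F(a,u)+w(u,v)+d_F(v,b)$, for each $(u,v)\in R_\nu\setminus F$.

Here $u$ is the tail of an edge in $H^+(a,F)$, and $v$ is the head of an edge in $H^-(b,F)$. So only $2n^{1+\varepsilon_1}$ different pairs occur on the right-hand sides of all these equations together.

To answer a query, we search from $(s,t)$ through the right-hand sides, without expanding pairs solved by earlier queries. We then solve the new equations in increasing order of value by Knuth's generalization of Dijkstra's algorithm [Knu77]. It applies because each term of the second kind exceeds both of its unknowns. Every computed value is the length of a walk in $G-F$, and induction on the distance shows that the shortest one is found. Each pair is expanded at most once over the whole sequence, so $q$ queries take $(n+q)n^{O(\varepsilon_2)}$ time. ∎

## A Omitted Proofs of Sections 2 and 4

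*Proof of Lemma 4.* Replace $w(e)$ by $nN\,w(e)+r(e)$, where the $r(e)$ are independent and uniform in $\{1,\dots,N\}$. The perturbations on a simple path sum to less than $nN$, so division by $nN$, rounded down, recovers all distances.

If the claim fails, then for some $X,Y,s,a,b$ and some $e=(u,v)\in X$, the new weights satisfy
$$d_X(s,a)+d_{Y\cup\{e\}}(a,u)+w(e)+d_{Y\cup\{e\}}(v,b)=d_X(s,b),$$
with all terms finite. Only $w(e)$ depends on $r(e)$, so this has probability at most $1/N$. There are $n^{O(h)}$ such equations. For a sufficiently large $N=n^{O(h)}$, some choice of perturbations satisfies none of them. ∎

*Proof of Lemma 10.* We construct vertex sets $\emptyset=X_0\subseteq X_1\subseteq\dots\subseteq X_D$ such that removing $X_i$ from the tree leaves components of at most $n/B^i$ vertices. In each component left by $X_{i-1}$, repeatedly take a deepest vertex whose remaining subtree has more than $n/B^i$ vertices, add it to $X_i$, and set its subtree aside. This adds at most $B$ vertices per component. Since $B^D>n$, the set $X_D$ contains all vertices.

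The marks of an edge with head $v$ are, for every $i$ with $v\notin X_{i-1}$, the vertices of $X_i$ in the component of $v$ left by $X_{i-1}$. There are at most $DB$ of them.

Given a path from the root, let $u_i$ be its last vertex that is in $X_i$ or is the root. Its $i$-th block runs from $u_{i-1}$ to $u_i$. If this block is non-empty, then $u_i\in X_i$, and all vertices of the block after $u_{i-1}$ lie in one component left by $X_{i-1}$. So $u_i$ is a mark of every edge in the block. For in-trees, reverse all edges. ∎
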